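\documentclass{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{The size of matrix factorizations over local rings of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that over a noetherian local ring of dimension $n$ and characteristic $p$, a matrix factorization supported at the closed point has size at least $\exp(\frac15(n^2/p)^{1/3})/7\sqrt n$. The ring can be arbitrarily singular, and the potential can be any element, including zero. This gives a stretched-exponential form of the bound conjectured by Buchweitz, Greuel and Schreyer, in positive and mixed characteristic, and a similar bound for the Betti numbers of periodic modules over singular rings.
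\end{abstract}

\tableofcontents

\section{Introduction}

A matrix factorization of an element $W$ in a commutative ring $R$ is a pair of square matrices whose product, in either order, is $W$ times the identity. Eisenbud \cite{Eis} showed that when $R$ is regular and local they describe the maximal Cohen-Macaulay modules over the hypersurface $R/W$. One of the oldest questions about them is how small the matrices can be.

Suppose that $R$ has dimension $n$ and the hypersurface has an isolated singularity. Buchweitz, Greuel and Schreyer \cite[Conj.~A]{BGS} conjectured an exponential lower bound for the rank of a non-free maximal Cohen-Macaulay module, which would imply that every non-trivial matrix factorization has size
$$s\geq 2^{\lfloor (n-1)/2\rfloor}.$$
For quadrics this follows from the work of Kn\"orrer \cite{Kno}, and Erman \cite{Erm} has proved the graded version of the conjecture for generic forms of given degree and strength. Both \cite{Erm} and \cite{BW} survey the other known cases. For an arbitrary $W$ the best published bounds that we know of are linear in $n$, and go back to Bruns \cite{Bru}; see \cite{LRT} for a recent linear bound for Ulrich modules.

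More is known about the analogous problem for bounded complexes. Walker \cite{Wal} proved the total rank conjecture for free resolutions, away from characteristic 2, by studying the tensor square of a resolution. VandeBogert \cite{Van} has recently used the Tate construction on the tensor square to treat differential modules over regular rings of characteristic 2, provided that they admit a free flag in the sense of \cite{ABI}. The grading, or the flag, is needed to bound the homology of a tensor product from above. A matrix factorization has neither, and without them that bound is false (Example \ref{noflag}).

In this paper we show that in characteristic $p$ we always have
\begin{equation}\label{bound}
s\;\geq\; B_p(n):=\frac{1}{7\sqrt n}\exp\Big(\frac15\Big(\frac{n^2}{p}\Big)^{1/3}\Big).
\end{equation}
We make no assumption on the order of $W$, and we use no grading. In fact we don't even need $R$ to be regular: the bound holds over every noetherian local ring of dimension $n$ and characteristic $p$, for every matrix factorization whose support is the closed point (Theorem \ref{mainthm}). It follows that it also holds in mixed characteristic, ramified or not, with $n-1$ in place of $n$.

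This does not prove the conjecture. Our exponent grows like $n^{2/3}$ rather than $n$, we bound the size of the matrices rather than the ranks of their cokernels, and we say nothing about rings containing $\mathbb{Q}$.

The proof compares two complexes built from the endomorphism algebra $A$ of the factorization. One is the tensor power $A^{\otimes N}$, for $N$ a power of $p$. It has large rank, but it is annihilated by every function that annihilates $A$. The other is obtained from it by adding Tate differentials. It has about the same rank as $A$ up to homotopy, but it contains a class whose annihilator is the $N$th power of that of $A$. We measure both complexes by tensoring them with vector bundles on a blow-up of $\Spec R$ and taking cohomology. Semicontinuity then gives an inequality (\ref{mainineq}) for the Hilbert polynomials of these bundles, and a suitable choice of polynomial gives (\ref{bound}).

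Several of the ingredients come from elsewhere. The Tate construction on a $p$th tensor power goes back to Smith and Steenrod; its use for bounding ranks is due to VandeBogert \cite{Van}, and it is applied to Betti numbers for general $p$ in \cite{TP}. Our vector bundles are the supernatural bundles of Eisenbud and Schreyer \cite{ES}, and pairing them with a free complex is the basic operation of Boij-S\"oderberg theory \cite{ES, EE}. That theory has been applied to the toral rank problem by Zoller \cite{Zol} and to differential modules by Banks \cite{Ban}. Chebyshev polynomials enter in much the same way as in the work of Borwein, Erd\'elyi and K\'os \cite{BEK} on polynomials with a zero of high order.

The paper is organized as follows.

Section 2.1 contains the definitions and some routine reductions. In Section 2.2 we set up the Tate construction as a one-parameter family of complexes, and work out its effect on ranks and on annihilators.

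In Section 2.3 we construct the blow-up and the vector bundles, and prove four estimates for hypercohomology. Section 2.4 puts these together to prove the theorem.

Section 3 gives the consequences for hypersurface singularities, for the cohomology of sheaves on projective hypersurfaces, and for periodic modules.

\section{$\Z_2$-graded complexes}

In this section we prove (\ref{bound}). Throughout, $(R,\fm,k)$ is a noetherian local ring of dimension $n\geq 1$ containing $\mathbb{F}_p$, and $\ell$ denotes length. Tensor products of graded objects follow the Koszul sign rule.

\subsection{Matrix factorizations and isolated complexes}

\begin{defn} A \textit{matrix factorization} of $W\in R$ is a $\Z_2$-graded free $R$-module $M=M_0\oplus M_1$ of finite rank, with an odd endomorphism $d$ such that $d^2=W$. If $W=0$ we call it a \textit{free complex}. It is \textit{contractible} if $dh+hd=1$ for some odd endomorphism $h$. Its \textit{support} is the set of primes at which its localization is not contractible, and we call it \textit{isolated} if its support is contained in $\{\fm\}$.
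\end{defn}

If $M$ is contractible at some prime then $M_0$ and $M_1$ have the same rank $s$, which we call the \textit{size} of $M$.

For any odd $h$ the map $dh+hd$ commutes with $d$, so $M$ is contractible as soon as one such map is invertible. In particular $M$ is contractible if and only if $M\otimes k$ is. A unit entry in the matrix of $d$ splits off a contractible summand of size 1, so every matrix factorization is a direct sum of such summands and a \textit{minimal} factorization, meaning one with all its entries in $\fm$.

Now fix a matrix factorization $M$ of size $s$, with support equal to $\{\fm\}$. This condition is preserved by any local homomorphism $R\to R'$ such that $\fm R'$ is primary to the maximal ideal. So without changing $n$ or $s$ we can complete $R$, extend its residue field, divide by a minimal prime of maximal dimension, and normalize. We can also discard contractible summands of $M$. Finally $B_p(n)<1$ for $n<10$. Hence for the rest of Section 2 we may assume:
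\begin{itemize}
\item $R$ is a complete normal local domain of dimension $n\geq 10$, with an algebraically closed coefficient field $k$.
\item $M$ is minimal.
\end{itemize}

Let $A=\End_R(M)$, with the differential given by the graded commutator with $d$. This squares to zero because $W$ is central. So $A$ is a $\Z_2$-graded dg-algebra, and as a free complex it is minimal and isolated, of rank
$$r=4s^2.$$
For a power $q$ of $p$, we write $A^{[q]}$ for the dg-algebra obtained by base change along the $q$th power map of $R$. It too is minimal and isolated, of rank $r$.

For any free complex $F$ we put
$$\beta(F)=\dim_k H(F\otimes k),$$
which is the rank of its minimal summand.

\begin{eg}\label{noflag} Let $k$ have characteristic 2, and let $G$ be the free module $k[[x,y]]^2$ with the square-zero endomorphism
$$\begin{pmatrix} xy & x^2\\ y^2 & xy\end{pmatrix}.$$
Its homology is $k$, but $G\otimes G$ is the Koszul complex on $x^2$ and $y^2$, whose homology has length 4. So the inequality $\ell H(G\otimes G)\leq \operatorname{rank}(G)\,\ell H(G)$, which holds for bounded complexes, fails here.
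\end{eg}

\subsection{The Tate deformation}

Let $F$ be a free complex over a $k$-algebra. Cyclic permutation of the factors is an automorphism $\sigma$ of the complex $F^{\otimes p}$, and $\tau=\sigma-1$ satisfies $\tau^p=0$.

\begin{defn} For a scalar or an indeterminate $u$, the \textit{Tate deformation} $T_u(F)$ is the module $F^{\otimes p}\oplus F^{\otimes p}[1]$ with differential $d+u\partial$, where $d$ is the differential of the direct sum and
$$\partial(x,y)=(\tau^{p-1}y,\;\tau x).$$
\end{defn}

This is a free complex, since $\partial^2=0$ and $\partial$ anticommutes with $d$. It is functorial for chain maps and commutes with base change. If $z\in F$ is an even cycle then $(z^{\otimes p},0)$ is an even cycle in $T_u(F)$, which we just call $z^{\otimes p}$. Note that on a free module over $k[\sigma]=k[\tau]/\tau^p$, the operator $\partial$ is split exact.

\begin{lem}\label{tateiso} If $F$ is a contractible free complex over a local $k$-algebra, then $T_u(F)$ is contractible, even when $u$ is an indeterminate. In particular, for $u\in k$, the operation $T_u$ preserves isolated complexes.
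\end{lem}
\begin{proof} The complex $F$ is a direct sum of cones on identity maps, so it has a finite auxiliary $\Z$-grading in which $d$ has degree $-1$ and has a contraction of degree $1$. Then the same is true of $F^{\otimes p}\oplus F^{\otimes p}[1]$; let $h$ be the contraction. The operator $\partial$ has auxiliary degree zero, so
$$(d+u\partial)h+h(d+u\partial)=1+u(\partial h+h\partial)$$
is unipotent, and hence invertible.
\end{proof}

\begin{lem}\label{taterank} For $u\in k^*$ we have $\beta(T_u(F))=2\beta(F)$.
\end{lem}
\begin{proof} We may work over $k$, and write $F=H\oplus C$ where $H$ has zero differential and $C$ is contractible. Choose a homogeneous basis of $H$. Then $F^{\otimes p}$ is a direct sum of three $\sigma$-stable subcomplexes: the span of the elements $v^{\otimes p}$ for $v$ in the basis, the complex $C^{\otimes p}$, and a complex of the form $k[\sigma]\otimes C'$. On the first, both $d$ and $\tau$ vanish, since $(-1)^{p-1}=1$ in $k$. So it contributes $2\dim H$ to the homology. The second contributes nothing by Lemma \ref{tateiso}. The third contributes the tensor product of $C'$ with an acyclic complex of vector spaces, which is acyclic.
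\end{proof}

So for $u\neq 0$ the rank hardly grows. The annihilators, on the other hand, get raised to the $p$th power.

\begin{lem}\label{tateann} Let $F$ be a free complex over a discrete valuation ring $V\supset k$, and let $g\in V$ be a non-zero non-unit. Suppose $z\in F$ is an even cycle whose homology class has annihilator contained in $(g)$. Then for $u\in k^*$, the class of $z^{\otimes p}$ in $H(T_u(F))$ has annihilator contained in $(g^p)$.
\end{lem}
\begin{proof} First take $F$ to be the Koszul complex $K(g)$, with an even generator $1$ and an odd generator mapping to $g\cdot 1$, and take $z=1$. Grade $T_u(F)=\bigoplus_{i=0}^p T_i$ by the number of odd tensor factors. Then $d$ lowers $i$ by one and is divisible by $g$, while $\partial$ preserves $i$, vanishes on $T_0$, and is split exact on $T_i$ for $0<i<p$. Suppose that
$$a\cdot 1^{\otimes p}=(d+u\partial)(y_0+\dots+y_p),\qquad y_i\in T_i.$$
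This implies that $dy_1=a\cdot 1^{\otimes p}$, and that $u\partial y_i=-dy_{i+1}$ for $0<i<p$. We claim that we can arrange for $y_i$ to be divisible by $g^{p-i}$, for all $i\geq 1$. This is vacuous for $i=p$. If it holds for $i+1$ then $\partial y_i$ is divisible by $g^{p-i}$, so by split exactness $y_i\equiv u\partial w$ modulo $g^{p-i}$, for some $w\in T_i$. Subtracting $(d+u\partial)w$ changes only $y_i$ and $y_{i-1}$, and proves the claim for $i$. The case $i=1$ shows that $a\in(g^p)$.

In general, let $L$ be the fraction field of $V$. Since $L/V$ is injective there is a homomorphism $H_0(F)\to L/V$ sending $[z]$ to $1/g$. Its image is generated by $1/(cg)$ for some non-zero $c\in V$. Over $V$ every map between the homologies of two free complexes is induced by a chain map, so we get a chain map $F\to K(cg)$ sending $z$ to a unit multiple of $c\cdot 1$. If $a$ annihilates $[z^{\otimes p}]$ then $ac^p$ annihilates $[1^{\otimes p}]$, and by the first case $ac^p\in(c^pg^p)$.
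\end{proof}

\subsection{Some geometry on a blow-up}

\subsubsection{The annihilator divisor}

By a \textit{model} we mean the normalization $X$ of the blow-up of $\Spec R$ at an $\fm$-primary ideal. It is projective over $R$, it agrees with $\Spec R$ away from the closed point, and $H^0(X,\cO_X)=R$. The closed fibre has dimension $n-1$, so coherent sheaves on $X$ have no cohomology in degrees $\geq n$.

Let $I_j$ be the ideal of $j\times j$ minors of the differential of $A$. Since $A$ is minimal and isolated, $I_j$ is $\fm$-primary for $1\leq j\leq r/2$, and is zero for larger $j$. From now on we only consider models on which all the non-zero $I_j$ become invertible. Over any local ring $\cO$ of such a model the differential has a Smith normal form: some entry generates $I_1\cO$, we can use it to clear its row and column, and we continue by induction. The non-zero diagonal entries satisfy
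$$g_1\,|\,g_2\,|\cdots|\,g_{r/2}.$$
The last one, $g=g_{r/2}$, is a local equation for the effective Cartier divisor $D$ defined by
$$I_{r/2}\,\cO_X=I_{r/2-1}\,\cO_X(-D).$$
This divisor is compatible with pull-back between models. Its support is the closed fibre, and $\cO_X(-D)\subset\fm\cO_X$.

\begin{lem}\label{ann} The class of $1$ in $H(A^{[q]}\otimes\cO)$ has annihilator $(g^q)$. Multiplication by $g^q$ is null-homotopic on $A^{[q]}\otimes \cO$.
\end{lem}
\begin{proof} The differential of $A^{[q]}\otimes\cO$ has Smith normal form with entries $g_j^q$. The complex is exact over the fraction field, so its homology is the torsion submodule of the cokernel of the differential, which is $\bigoplus_j\cO/g_j^q$. This has annihilator $(g^q)$. It is also a ring, so its unit element has the same annihilator. Thus $g^q=d\eta$ for some odd $\eta$, and left multiplication by $\eta$ is the required homotopy.
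\end{proof}

\subsubsection{Approximation by a parameter ideal}\label{approx}

The line bundle $\cO_X(-D)$ need not be generated by its sections, so we approximate it by one that is. The ideals
$$\fa_j=H^0(X,\cO_X(-jD))\subset R$$
are $\fm$-primary for $j\geq 1$, are independent of the model, and satisfy $\fa_i\fa_j\subset\fa_{i+j}$. We use the following `volume equals multiplicity' theorem of Cutkosky \cite{Cut}. For any such family of ideals, in an analytically unramified equicharacteristic local ring of dimension $n$ with perfect residue field, the two limits
\begin{equation}\label{volume}
v=\lim_{j\to\infty}\frac{\ell(R/\fa_j)}{j^n/n!}=\lim_{j\to\infty}\frac{e(\fa_j)}{j^n}
\end{equation}
exist and are equal. Here $e(-)$ is the Hilbert-Samuel multiplicity. In our case $\fa_j$ lies in the integral closure of $\fm^j$, so $v\geq 1$.

Given $\varepsilon>0$, we can therefore choose a power $m$ of $p$ such that $e=e(\fa_m)$ satisfies
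\begin{equation}\label{eps}
e-m^nv\leq\varepsilon e.
\end{equation}
Let $J=(f_1,\dots,f_n)$ be a minimal reduction of $\fa_m$, so $e(J)=e$. Fix a model $X$ on which $J$ also becomes invertible, and write $J\cO_X=\cO_X(-E)$. Since $J\subset\fa_m$ we have
$$E\geq mD.$$
The sections $f_i$ define a morphism $\psi:X\to\PP^{n-1}_k$ with $\psi^*\cO(1)=\cO_X(-E)$.

The ring $R$ is finite of rank $e$ over $k[[f_1,\dots,f_n]]$. If $B$ denotes the blow-up of this power series ring at its maximal ideal, then $\psi$ factors through a proper map $\psi':X\to B$ of generic degree $e$, and $E$ is the pre-image of the exceptional divisor $\PP^{n-1}\subset B$. Let $\zeta$ be the generic point of that divisor. Its local ring is a discrete valuation ring and $X$ is integral, so over this local ring $\psi'$ is flat, and hence finite of degree $e$.

\subsubsection{Supernatural bundles}

Following \cite{ES}, let $Y=(\PP^1)^{n-1}$ and let $\varphi:Y\to\PP^{n-1}$ be the map that multiplies together $n-1$ binary linear forms. It is finite and flat, and $\varphi^*\cO(1)=\cO(1,\dots,1)$. For $\ba\in\Z^{n-1}$ we define a vector bundle on $X$ by
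$$\cV(\ba)=\psi^*\varphi_*\cO_Y(\ba).$$
For $t\in\Z$ we write $\ba+t$ for the vector with entries $a_i+t$, so that $\cV(\ba+t)=\cV(\ba)(-tE)$. We also write $|\ba|=1+\max|a_i|$, and $h^*$ for the total dimension of sheaf cohomology.

\begin{lem}\label{counts} There is a constant $C$, independent of $\ba$, such that
$$h^*(E,\cV(\ba)|_E)\leq e\prod_i|a_i|+C|\ba|^{n-2}$$
for all $\ba$, and
$$\ell\big(H^0(X,\cV(\ba))/H^0(X,\cV(\ba+1))\big)\geq e\prod_i a_i-C|\ba|^{n-2}$$
whenever all the $a_i$ are non-negative.
\end{lem}
\begin{proof} By the K\"unneth formula, $h^*(Y,\cO(\ba))=\prod|a_i+1|$. A coherent sheaf $\mathcal{G}$ on $Y$ of generic rank $\gamma$ contains $\cO(-c,\dots,-c)^{\gamma}$ for some $c$, with a quotient supported in dimension at most $n-2$. Hence
$$h^*(Y,\mathcal{G}(\ba))=\gamma\prod|a_i|+O(|\ba|^{n-2}).$$
By the Leray spectral sequence and the projection formula, $h^*(E,\cV(\ba)|_E)$ is at most the sum of these numbers over the sheaves $\mathcal{G}=\varphi^*R^j\psi_*\cO_E$. These have generic rank $e$ for $j=0$, and zero for $j>0$. This proves the first estimate.

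For the second, recall that $\cO(1)$ is ample on $B$. So for some $c$ there are sections $w_1,\dots,w_e$ of $\cO_X(-cE)$ which give a basis of $\psi'_*\cO_X(-cE)$ at $\zeta$. They define a linear map
$$H^0(Y,\cO(\ba-c))^{e}\to H^0(X,\cV(\ba)),\qquad (y_j)\mapsto\sum w_j\,\psi^*y_j.$$
Any non-zero $(y_j)$ has non-zero image in the fibre of $\psi'_*\cV(\ba)$ at $\zeta$, whereas sections of $\cV(\ba+1)$ map to zero there. So the length in question is at least $e\,h^0(Y,\cO(\ba-c))$.
\end{proof}

The next lemma says that $E$ is a good approximation to $mD$, as far as these bundles are concerned. Fix once and for all an embedding of $\varphi_*\cO_Y$ as a sub-bundle of some $\cO(c_0)^{\mu}$. The numbers $c_0\geq 0$ and $\mu$ do not depend on $\varepsilon$.

\begin{lem}\label{error} Fix $N\geq1$, and suppose that $0\leq a_i\leq 2nb$ for all $i$. Then as $b\to\infty$,
$$\ell\left(\frac{H^0(X,\cV(\ba)(-NbmD))}{H^0(X,\cV(\ba+Nb))}\right)\leq \Big(\varepsilon\mu\frac{(2n+N)^n}{n!}+o(1)\Big)eb^n.$$
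\end{lem}
\begin{proof} The line bundle $\cO_Y(2nb-\ba)$ is globally generated and $k$ is infinite. So it has a section that is non-zero at the finitely many points of $Y$ lying over the points $\psi(\xi)$, where $\xi$ runs over the generic points of $E$. Multiplying by this section and using our fixed embedding, we get a map
$$\cV(\ba)\to\cO_X(-(2nb+c_0)E)^{\mu}$$
which is injective on the fibre at each $\xi$.

Put $S=(2n+N)b+c_0$. Since $E\geq mD$, this map sends a section of $\cV(\ba)(-NbmD)$ to a $\mu$-tuple of elements of $\fa_{mS}$. If all of these elements lie in $J^S$, then the section lies in $\cV(\ba)(-NbE)$ at each $\xi$, and hence everywhere, because $X$ is normal. So the length in question is at most $\mu\,\ell(\fa_{mS}/J^S)$. By (\ref{volume}),
$$\ell(\fa_{mS}/J^S)=(e-m^nv+o(1))\,S^n/n!,$$
and we conclude using (\ref{eps}).
\end{proof}

\subsubsection{Hypercohomology}

Fix a finite affine cover of $X$, and let $\check C(-)$ denote the alternating \v Cech complex. For a free complex $F$ and a coherent sheaf $\cV$ on $X$ we put
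$$\HH(F,\cV)=H(F\otimes_R\check C(\cV)),\qquad h(F,\cV)=\dim_k\HH(F,\cV).$$
The \v Cech complex is bounded, so both of the usual spectral sequences come from finite filtrations. One of them starts from $H(F\otimes_R H^i(X,\cV))$, and shows that $\HH(F,\cV)$ is a finitely generated $R$-module. If $F$ is isolated this module is supported at $\fm$, so $h(F,\cV)$ is finite. The other starts from $H^i(X,\mathcal{H}(F\otimes\cV))$, where $\mathcal{H}$ denotes the homology sheaf.

In the following four lemmas $F$ is an isolated free complex, and $\cV$ is a vector bundle on $X$.

\begin{lem}\label{step} We have
$$|h(F,\cV)-h(F,\cV(-E))|\leq h(F,\cV|_E)\leq\beta(F)\,h^*(E,\cV|_E).$$
\end{lem}
\begin{proof} The first inequality comes from the long exact sequence. For the second, use the first spectral sequence and a composition series of each $H^i(E,\cV|_E)$.
\end{proof}

\begin{lem}\label{lower} Let $z\in F$ be an even cycle. Suppose that at each generic point $\xi$ of $D$, the class of $z$ in $H(F\otimes\cO_{X,\xi})$ has annihilator contained in $(g^j)$. Then
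$$h(F,\cV)\geq\ell\big(H^0(X,\cV)/H^0(X,\cV(-jD))\big).$$
\end{lem}
\begin{proof} Consider the map $H^0(X,\cV)\to\HH(F,\cV)$ sending $y$ to $[z\otimes y]$. If $y$ is in the kernel then $z\otimes y$ is a boundary over each $\cO_{X,\xi}$, so $y$ is divisible by $g^j$ there. By normality $y$ is a section of $\cV(-jD)$.
\end{proof}

The corresponding upper bound uses a \v Cech argument of the kind familiar from the Brian\c con-Skoda theorem.

\begin{lem}\label{upper} Let $q=mb$, where $b$ is a power of $p$, and let $G=(A^{[q]})^{\otimes N}$ for some $N\geq 1$. Then
$$h(G,\cV)\leq r^N\sum_{t=0}^{nb-1}h^*(E,\cV(-tE)|_E).$$
\end{lem}
\begin{proof} Since $bE\geq qD$, the inclusion $\cV(-bE)\to\cV$ is locally divisible by $g^q$. Applying Lemma \ref{ann} to the first factor of $G$, we see that $G\otimes\cV(-bE)\to G\otimes\cV$ is zero on homology sheaves. By the second spectral sequence, the induced map on hypercohomology raises the filtration by \v Cech degree. This filtration has at most $n$ non-zero steps, so the composite of $n$ such maps,
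$$\HH(G,\cV(-nbE))\to\HH(G,\cV),$$
is zero. Therefore $\HH(G,\cV)$ injects into $\HH(G,\cV|_{nbE})$. Now filter $\cV|_{nbE}$ by the order of vanishing along $E$, and apply Lemma \ref{step}.
\end{proof}

The important point is that the number of terms in this sum does not depend on $N$.

\begin{lem}\label{semi} Fix $j\geq 1$. For all but finitely many $u\in k$,
$$h(T_u(F)^{\otimes j},\cV)\leq 2^j\,h(F^{\otimes pj},\cV).$$
\end{lem}
\begin{proof} Treat $u$ as an indeterminate, take the tensor power over $R[u]$, and consider the complex $T_u(F)^{\otimes j}\otimes_R\check C(\cV)$. It is flat over $k[u]$. Its homology $H$ is finitely generated over $R[u]$, by the first spectral sequence. By Lemma \ref{tateiso}, $H$ vanishes after localizing at any non-maximal prime of $R$, so it is killed by a power of $\fm$, and is finitely generated over $k[u]$.

If we specialize $u$ to $u_0\in k$, the dimension of the homology is the sum of the dimensions of the kernel and the cokernel of $u-u_0$ on $H$. This is always at least the rank of $H$, with equality for all but finitely many $u_0$. At $u_0=0$ the complex $T_0(F)^{\otimes j}$ is a direct sum of $2^j$ shifted copies of $F^{\otimes pj}$.
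\end{proof}

\subsection{The size of an isolated matrix factorization}

We can now compare the two complexes from the introduction. Everything that depends on the blow-up cancels out, and we are left with a statement about real polynomials.

\begin{prop}\label{mainprop} Let $N$ be a power of $p$ (possibly $1$). Let $P$ be a real polynomial of degree $n-1$, with positive leading coefficient and with all its roots in $[-2n,0]$. Then
\begin{equation}\label{mainineq}
\int_0^N P\;\leq\; Nr\int_{-2n}^0|P|\;+\;(2r)^N\int_{-2n}^{-n}|P|.
\end{equation}
\end{prop}
\begin{proof} Write $N=p^\nu$. We may assume that $P(x)=\prod(x+x_i)$, with $0\leq x_i\leq 2n$. Fix $\varepsilon>0$, and choose $m$, $J$ and $X$ as in Section \ref{approx}. For a power $b$ of $p$, put
$$q=mb,\qquad a_i=\lceil bx_i\rceil,\qquad \cV_t=\cV(\ba+t).$$

Let $F_0=A^{[q]}$, and define $F_i=T_{u_i}(F_{i-1})$ for $1\leq i\leq\nu$. By Lemma \ref{semi} we can choose the scalars $u_i\in k^*$, one after another, so that
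$$h\big(F_i^{\otimes N/p^i},\cV_{-2nb}\big)\leq 2^{N/p^i}\,h\big(F_{i-1}^{\otimes N/p^{i-1}},\cV_{-2nb}\big).$$
The exponents of 2 add up to less than $N$. So by Lemma \ref{upper},
$$h(F_\nu,\cV_{-2nb})\leq 2^N h(F_0^{\otimes N},\cV_{-2nb})\leq(2r)^N\sum_{t=-2nb}^{-nb-1}h^*(E,\cV_t|_E).$$
By Lemma \ref{taterank} we have $\beta(F_\nu)=2^\nu r\leq Nr$, so Lemma \ref{step} gives
$$h(F_\nu,\cV_0)\leq h(F_\nu,\cV_{-2nb})+Nr\sum_{t=-2nb}^{-1}h^*(E,\cV_t|_E).$$
The first estimate in Lemma \ref{counts} bounds both of these sums by Riemann sums for $|P|$. Thus as $b\to\infty$,
\begin{equation}\label{above}
h(F_\nu,\cV_0)\leq eb^n\Big(Nr\int_{-2n}^0|P|+(2r)^N\int_{-2n}^{-n}|P|+o(1)\Big).
\end{equation}

For a bound in the other direction, define cycles $z_i\in F_i$ by $z_0=1$ and $z_i=z_{i-1}^{\otimes p}$. By Lemmas \ref{ann} and \ref{tateann}, the class of $z_\nu$ at each generic point of $D$ has annihilator contained in $(g^{Nq})$. So Lemma \ref{lower} gives
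$$h(F_\nu,\cV_0)\geq\ell\left(\frac{H^0(\cV_0)}{H^0(\cV_{Nb})}\right)-\ell\left(\frac{H^0(\cV_0(-NbmD))}{H^0(\cV_{Nb})}\right).$$
We bound the first term using the second estimate in Lemma \ref{counts}, and the second term using Lemma \ref{error}, to get
\begin{equation}\label{below}
h(F_\nu,\cV_0)\geq eb^n\Big(\int_0^NP-\varepsilon\mu\frac{(2n+N)^n}{n!}-o(1)\Big).
\end{equation}
Compare (\ref{above}) with (\ref{below}), let $b\to\infty$, and then let $\varepsilon\to0$.
\end{proof}

To use this we want a polynomial that is bounded on $[-2n,0]$, is exponentially small on $[-2n,-n]$, and grows as fast as possible to the right of zero. Let
$$l=\lceil (n-1)/2\rceil,\qquad l'=\lfloor (n-1)/2\rfloor,$$
let $C_l$ be the Chebyshev polynomial defined by $C_l(\cos\theta)=\cos l\theta$, and take
$$P(x)=C_l\Big(1+\frac xn\Big)\Big(1+\frac{2x}{3n}\Big)^{l'}.$$

\begin{lem}\label{cheb} If $N$ is a power of $p$ with $N\log 2r\leq l'$, then
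$$0.9\,l\sqrt{N/n}\leq\log 12nr.$$
\end{lem}
\begin{proof} The polynomial $P$ satisfies the hypotheses of Proposition \ref{mainprop}. We have $|P|\leq 1$ on $[-2n,0]$, and $|P|\leq 3^{-l'}$ on $[-2n,-n]$. Since $(2r)^N\leq 3^{l'}$, the right-hand side of (\ref{mainineq}) is at most
$$2nNr+n\leq 3nNr.$$
For $0\leq y\leq 1$ we have $\cosh(1.3y)\leq 1+y^2$, and hence
$$C_l(1+y^2)\geq\cosh(1.3\,ly)\geq\tfrac12\exp(1.3\,ly).$$
Now $N\leq n$ and $1.3/\sqrt2>0.9$, so integrating over $[N/2,N]$ shows that the left-hand side of (\ref{mainineq}) is at least $\frac N4\exp(0.9\,l\sqrt{N/n})$.
\end{proof}

It remains to choose $N$. Put $\lambda=\log 12nr$, and suppose first that $\lambda\leq l'$. Let $N$ be the largest power of $p$ with $N\lambda\leq l'$, so $N>l'/p\lambda$. Then Lemma \ref{cheb} applies, and gives
$$\lambda^3\geq 0.81\,\frac{l^2l'}{np}.$$
Since $n\geq 10$ we have $l\geq 0.45n$ and $l'\geq 0.4n$, so $\lambda^3\geq 0.064\,n^2/p$, that is
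$$\lambda\geq 0.4\,(n^2/p)^{1/3}.$$
If instead $\lambda>l'$ then this last inequality is immediate. As $12nr=48ns^2<(7\sqrt n\,s)^2$, we have proved:

\begin{thm}\label{mainthm} Let $R$ be a noetherian local ring of dimension $n\geq1$ containing $\mathbb{F}_p$, and let $W\in R$ be any element. Then a matrix factorization of $W$ whose support is the closed point has size at least
$$B_p(n)=\frac{1}{7\sqrt n}\exp\Big(\frac15\Big(\frac{n^2}{p}\Big)^{1/3}\Big).$$
\end{thm}

\begin{rem} The exponent $2/3$ comes from balancing the two terms on the right of (\ref{mainineq}). The second term allows us to take $N$ as large as $n/\log r$, and then the first forces $\log r$ to be at least of order $\sqrt{nN}$. To get an exponential bound by this route one would need a substitute for $A^{\otimes N}$ with a much smaller rank, and we don't know of one.
\end{rem}

\section{Hypersurfaces and periodic modules}

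\subsection{The Buchweitz-Greuel-Schreyer bound}

We first remove the assumptions that the support is a point, and that the ring contains a field.

\begin{cor}\label{general} Let $R$ be a noetherian ring, and let $M$ be a matrix factorization over $R$ of size $s$. Suppose that the support of $M$ has a minimal prime $\mathfrak{q}$ of height at least $n\geq 2$, whose residue field has characteristic $p$. Then $s\geq B_p(n-1)$. If $R$ contains $\mathbb{F}_p$, then $s\geq B_p(n)$.
\end{cor}
\begin{proof} After localizing at $\mathfrak{q}$ the support is the closed point, and this remains true over any non-zero quotient ring. The ring $R_{\mathfrak{q}}/p$ has dimension at least $n-1$, or at least $n$ if $p=0$ in $R$. Divide by part of a system of parameters to get exactly this dimension, and apply Theorem \ref{mainthm}.
\end{proof}

Now let $R$ be a regular local ring, and let $W$ be a non-zero element of its maximal ideal. By \cite{Eis}, a non-zero maximal Cohen-Macaulay module over $R/W$ with no free summands is the cokernel of a minimal matrix factorization, whose size is the number of generators of the module. The support of this factorization is the locus where the module is not free, so it is a non-empty subset of the singular locus of $R/W$.

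\begin{cor}\label{hyp} Suppose that $R$ contains $\mathbb{F}_p$, and that the singular locus of $R/W$ has codimension at least $n\geq 2$ in $\Spec R$. Then every non-contractible matrix factorization of $W$ has size at least $B_p(n)$, and every non-free maximal Cohen-Macaulay module over $R/W$ needs at least $B_p(n)$ generators.

If instead $R$ has mixed characteristic $(0,p)$ and dimension $n\geq 2$, and $R/W$ has an isolated singularity, then the same holds with $B_p(n-1)$.
\end{cor}

\subsection{Sheaves on projective hypersurfaces}

Let $i:Z\hookrightarrow\PP^n$ be a smooth irreducible hypersurface of degree at least $n+1$, over an algebraically closed field. For an object $\mathcal{C}$ of $D^b(Z)$, Brown and Walker \cite{BW} consider the number
$$\rho(\mathcal{C})=\sum_{j=0}^n h^*\big(\PP^n,\;i_*\mathcal{C}\otimes\Omega^j_{\PP^n}(j)\big),$$
which counts the line bundles on the first page of the Beilinson spectral sequence. They conjecture that it is at least $2^{\lfloor n/2\rfloor+1}$ whenever $\mathcal{C}\neq 0$. They also prove that $\rho(\mathcal{C})$ is twice the size of the minimal graded matrix factorization assigned to $\mathcal{C}$ by Orlov's functor. In this range of degrees that functor is fully faithful, so the factorization is non-zero if $\mathcal{C}$ is, and we can apply Corollary \ref{hyp} at the vertex of the cone over $Z$.

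\begin{cor} In characteristic $p$, every non-zero $\mathcal{C}\in D^b(Z)$ has
$$\rho(\mathcal{C})\geq 2B_p(n+1).$$
\end{cor}

\subsection{Periodic modules}

The case $W=0$ of Theorem \ref{mainthm} says something about rings that are far from being hypersurfaces. Let $L$ be a non-zero finitely generated module over a local ring, and suppose that $L$ is isomorphic to its own second syzygy. Then its minimal resolution folds up into a minimal $\Z_2$-graded free complex, and this is contractible at every prime where $L$ is free.

\begin{cor} Let $R$ be a noetherian local ring of dimension $n\geq 1$ containing $\mathbb{F}_p$. If $L$ is as above and is locally free on the punctured spectrum, then all the Betti numbers of $L$ are at least $B_p(n)$.
\end{cor}

For example, over a complete intersection any minimal resolution with bounded Betti numbers is eventually 2-periodic \cite{Eis}. So if $R$ is a complete intersection with an isolated singularity, and a module has bounded Betti numbers, then they are eventually either zero or at least $B_p(n)$.

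Finally, let $G$ be a differential module in the sense of \cite{ABI}, that is, an ungraded module with a square-zero endomorphism. If $G$ is free of rank $s$ then $G\oplus G$ is a free complex of size $s$. Over a regular local ring, an acyclic free complex is contractible. So we get a bound which doesn't require a flag.

\begin{cor} Let $R$ be a regular local ring of dimension $n\geq 1$ containing $\mathbb{F}_p$. A finite free differential module over $R$ whose homology is non-zero and of finite length has rank at least $B_p(n)$.
\end{cor}

\end{document}
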